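# THE WITTEN GENUS OF FANO MANIFOLDS: RATIONAL CURVES & A VANISHING THEOREM

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Witten genus of a projective string manifold is an Euler characteristic attached to its chiral differential operators. A conjecture of Höhn and Stolz predicts that it vanishes when the manifold is Fano. We prove this for Fano manifolds covered by unobstructed lines, with no assumption of symmetry or of a special ambient space. In the first half, the Witten genus is identified with the trace of a coherent cohomology class on a derived space of maps from an elliptic curve. In the second half, that class is extended over compact smooth varieties and is then shown to vanish by Hodge theory. We also construct projective string manifolds whose Witten genera span the ring of modular forms.

## §1. Introduction

A complex projective manifold $X$ of dimension $n$ carries a sheaf of holomorphic *chiral differential operators (CDOs)* when $p_1(X)=2\,\mathrm{ch}_2(X)$ vanishes rationally [GMS]. If $X$ is also spin, its Witten genus comes from twisting the associated graded bundle of that sheaf by $K_X^{1/2}$:

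$$W(X)=\prod_{m\ge1}(1-q^m)^{2n}\cdot\chi\Big(X,\;K_X^{1/2}\otimes\bigotimes_{m\ge1}\mathrm{Sym}_{q^m}(T_X\oplus\Omega^1_X)\Big).\tag{1.1}$$

For smooth manifolds, Cheung [Ch] constructed a spinor module over CDOs as a step towards a geometric theory of this genus. A basic task for such a theory is to explain why the genus vanishes when it does. Höhn and Stolz conjectured that positive Ricci curvature suffices [St]. For Kähler metrics this means that $W(X)=0$ for every Fano string manifold, a case singled out by Dessai [De]. The Kodaira vanishing theorem accounts only for the constant term of (1.1).

The known vanishing theorems in this setting use either a group action or a description of $X$ by equations. They include the theorems of Liu and Dessai on nonabelian actions [Liu, De], the residue computation of Landweber and Stong for complete intersections [HBJ], and its extension by Chen and Han [CH]. The closest recent results are due to Wiemeler. He treats toric Fano manifolds [Wi1] and intersections of hypersurfaces in manifolds with enough symmetry [Wi2].

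Physicists have proposed an intrinsic reason, namely the rational curves on $X$. Witten [Wit] and Tan and Yagi [TY] argued that instantons destroy the cohomology of CDOs on $\mathbb P^1$ and on complete flag manifolds. Yagi [Ya] extended the physical argument to manifolds containing a rational curve with trivial normal bundle, and asked about all Fano manifolds.

This paper derives the vanishing of the Witten genus from rational curves, with no bound on their anticanonical degree. We do not settle the Fano case in full, because we require a complete unobstructed family of such curves.

**§1.1. Overview of the paper.** A *system of unobstructed lines* on $X$ is a connected component of the space of genus zero stable maps whose members cover $X$ and are immersions $f:\mathbb P^1\to X$ with $H^1(f^*T_X)=0$. The basic example is a covering connected component of the Hilbert scheme of lines in a projective embedding, when it is smooth of the expected dimension.

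**Theorem 5.5.** *Let $X$ be a spin Fano manifold with $p_1(X)=0$ in $H^4(X,\mathbb Q)$. If $X$ has a system of unobstructed lines, then $W(X)=0$.*

§2 works out what $p_1(X)=0$ means for the lines. It also shows that a Fano string manifold satisfying Yagi's hypothesis is a $\mathbb P^1$-bundle (Proposition 2.3). The substance of the theorem therefore lies in lines of degree $2k\ge4$.

§3 concerns the derived space $\mathcal G$ of constant maps from an elliptic curve with one line attached. We define a class $\kappa\in H^{2k}(\mathcal G,\omega_{\mathcal G})$ whose trace is a nonzero multiple of $W(X)$ (Proposition 3.6). The idea that the Witten genus is the volume of the derived space of constant maps is Costello's [Co]. We need a volume form that extends to maps of positive degree, so we construct it directly. The $\sigma$-function enters much as it does in [AHS].

§4 maps $\mathcal G$, locally, into smooth spaces of stable maps. The tool is the attachment of free rational curves, due to Kollár, Miyaoka and Mori [Ko] and to Graber, Harris and Starr [GHS].

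§5 proves that $\kappa=0$. A Hartogs argument extends $\kappa$ to classes in $H^{2k}(\mathcal O)$ on compactifications of those smooth spaces. By Hodge theory such classes come from antiholomorphic forms, so they are determined by their restriction to the reduced space of $\mathcal G$. That space has no holomorphic $2k$-forms.

§6 applies the theorem to zero loci of homogeneous vector bundles. It also shows that the vanishing is not a general feature of projective manifolds:

**Proposition 6.3.** *The Witten genera of projective string manifolds span the ring of modular forms.*

The appendix contains two lemmas on the cohomology of compactifications.

**§1.2. Notations and conventions.** We work over $\mathbb C$. The *degree* of a curve in $X$ is its anticanonical degree, and an *immersion* is an unramified map. For a lattice $\Lambda\subset\mathbb C$ with Weierstrass function $\sigma$, and a bundle $\xi$ with Chern roots $x_i$, put $w(\xi)=\prod x_i/\sigma(x_i)$. If $p_1(X)=0$, then $W(X)$ is the modular form $\Lambda\mapsto\int_Xw(T_X)$ [HBJ].

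For a quasi-smooth derived stack $Z$, we write $\omega_Z$ for the determinant of the cotangent complex. Up to a shift this is the dualizing complex, and the relative version of this identification respects composition and base change [HL]. The trace of Serre duality is written $\int$.

Algebraic spaces are separated, and their connected components are of finite type. Compactifications are taken one component at a time.

## §2. Lines on a Fano Manifold

In this section we compute the canonical class of a family of lines. Formulas of this kind, involving $\mathrm{ch}_2(X)$, are due to de Jong and Starr [dJS] and Araujo and Castravet [AC].

**§2.1. Setting: a Fano manifold.** Until the end of §5, $X$ is a spin Fano manifold of positive dimension $n$ with $\mathrm{ch}_2(X)=0$ in $H^4(X,\mathbb Q)$. Every curve in $X$ has positive even degree. Recall that $X$ is rationally connected and simply connected [Ko].

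**Definition 2.2.** A **system of unobstructed lines** is a connected component $M$ of $\overline{\mathcal M}_{0,0}(X)$ such that:

- every member is an immersion $f:\mathbb P^1\to X$;
- every member satisfies $H^1(f^*T_X)=0$;
- the members cover $X$.

Its members are called *lines*, and their degree is written $2k$.

An immersion of $\mathbb P^1$ has no automorphisms, so $M$ is a smooth projective variety. Let $\pi:U\to M$ be the universal curve, $e:U\to X$ the evaluation map, and $L=\omega_{U/M}$. Then $\dim U=n+2k-2$. Let $N_\pi$ be the cone of $T_{U/M}\to e^*T_X$. In rational cohomology,

$$e^*c_1(X)=\pi^*A-kL,\qquad \pi_*(L^2)=0,\qquad \pi_*\mathrm{ch}_2(N_\pi)=0,\tag{2.1}$$

where the first equation defines the divisor class $A$ on $M$. These formulas hold for any $\mathbb P^1$-bundle of curves of degree $2k$ over a smooth projective base.

**Proposition 2.3.** *If rational curves of degree $2$ cover $X$, then $X$ is a $\mathbb P^1$-bundle and $W(X)=0$.*

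*Proof.* A stable map of genus zero and degree $2$ is irreducible and birational onto its image. Take a covering irreducible component of the space of these maps, and pull its universal curve back to a resolution.

The complex $R\pi_*(N_\pi\otimes e^*K_X^{1/2})$ has amplitude $[0,1]$ and rank zero. It is acyclic exactly at the free curves, where the normal bundle is trivial. The non-free locus is therefore the zero divisor of a determinant. By Riemann–Roch and (2.1) with $k=1$, its class is, up to sign,

$$\pi_*\big[\mathrm{ch}(N_\pi)\exp(-\pi^*A/2)(1-L^2/24)\big]_2=0.$$

An effective divisor with zero class is empty, so every member is free with trivial normal bundle. The component is then smooth, and its universal curve is étale over $X$, hence isomorphic to $X$. Finally, a $\mathbb P^1$-bundle bounds an oriented bundle of $3$-balls, so its Pontrjagin numbers vanish. ∎

**Lemma 2.4.** *Let $M$ be a system of unobstructed lines with $k\ge2$.*

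*(a) $U$ is Fano, $L$ is ample relative to $e$, and $\omega_{U/X}\cong L^{1-k}$.*

*(b) For $j\ge1$ there is a coherent sheaf $\mathcal F_j$ on $X$ with $Re_*L^{-j}\cong R\mathcal Hom(\mathcal F_j,\mathcal O_X)[2-2k]$. It is zero for $j<k-1$.*

*(c) There is a class $\nu\in H^{2k-2}(U,L^{1-k})$ whose trace along $e$ is $1$.*

*Proof.* (a) We have $T_M=R\pi_*N_\pi$, so Riemann–Roch gives $c_1(M)=A$. Hence

$$c_1(U)=A-L=\tfrac{k-1}{k}A+\tfrac1k e^*c_1(X),\qquad c_1(\omega_{U/X})=(1-k)L.$$

The class $4kA=\pi_*e^*c_1(X)^2$ is ample, being a positive multiple of the polarization pulled back from the Chow variety by a finite map. Since $U\to M\times X$ is finite, $U$ is Fano and $L$ is $e$-ample. On a Fano manifold, numerical and linear equivalence agree.

(b) By relative Kodaira vanishing, $Re_*(\omega_{U/X}\otimes L^j)$ is the sheaf $\mathcal F_j=e_*L^{j+1-k}$. Now apply duality. For $j<k-1$ this sheaf is torsion-free of generic rank zero.

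(c) By (b), the group in question is $\mathrm{Hom}(e_*\mathcal O_U,\mathcal O_X)$. Take the normalized trace of the finite algebra $e_*\mathcal O_U$. ∎

## §3. The Witten Genus as a Trace

This section defines the class $\kappa$ and computes its trace. Most of the work is to keep track of a trivialization of a determinant line bundle on a derived scheme.

**§3.1. Setting: maps from an elliptic curve.** Fix a system $M$ with $k\ge2$ and a class $\nu$ as above. Fix also a lattice $\Lambda$, an elliptic curve $E$ with $\mathrm{Pic}^0(E)=\mathbb C/\Lambda$, a point $p\in E$, and a trivialization of $T_E$.

Let $\mathfrak M$ be the derived stack of genus one stable maps $(f,\varrho):C\to X\times E$ with $\varrho$ of degree one. Marked points will be allowed in §4. Thus $C$ consists of $E$ and some trees of rational curves. The pairs $(C,\varrho)$ form a smooth Artin stack $\mathfrak C$, and the tangent complex of $\mathfrak M$ over $\mathfrak C$ is $R\Gamma(C,f^*T_X)$.

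A *comb* is a stable map whose trees are irreducible and immersed in $X$. These trees are its *tails*. A *line tail* is an unmarked tail belonging to $M$.

Consider the open substack of combs with at most one line tail. The smoothing parameter of the node of that tail cuts out a derived Cartier divisor $D$. Recording the tail and its node gives a map $\mu:D\to U$, and $\mathcal O(D)|_D=\mu^*L^{-1}$. Let $D_p\subset D$ be the divisor where the line is attached at $p$. Pullback by $\mu$ and the Gysin map give

$$R\Gamma(U,L^{1-k})\to R\Gamma\big(D_p,\mathcal O((k-1)D)\big)\to R\Gamma_{D_p}\big(\mathcal O((k-2)D)\big)[2].\tag{3.1}$$

Define $\kappa\in H^{2k}_{D_p}(\mathcal O((k-2)D))$ to be the image of $\nu$. The map (3.1) is natural under base change, and under attaching tails that are not lines at fixed points of $E\setminus p$.

**§3.2. Constant maps.** Let $\mathcal G_0\subset\mathfrak M$ be the part of degree zero. We recall its standard description; see e.g. [Co]. The algebra $R\Gamma(E,\mathcal O)$ is free on one generator of degree one. Evaluation at $p$ therefore identifies

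$$\mathcal G_0=\mathrm{Spec}_X\mathrm{Sym}(\Omega^1_X[1]),\qquad H^0(\mathcal G_0,\mathcal O)=\bigoplus_iH^i(X,\Omega^i_X).$$

Scaling the generator defines a $\mathbb G_m$-action, and the homogeneous units on $\mathcal G_0$ are the constants.

The formal neighbourhood of the trivial bundle in $\mathrm{Bun}_r(E)$ is $\widehat{\mathfrak{gl}}_r/GL_r$, where the hat denotes completion at zero. A matrix $x$ corresponds to $\bar\partial+x\,d\bar z$, with $d\bar z$ scaled so that in rank one $x$ is the coordinate of $\mathbb C/\Lambda$. The cohomology of this bundle is the complex $x:\mathbb C^r\to\mathbb C^r$. For a bundle $\xi$ on $X$, the family $f^*\xi$ defines a map $\mathcal G_0\to\widehat{\mathfrak{gl}}_r/GL_r$ under which $x$ becomes the Atiyah class. With a suitable scaling of the generator, invariant power series pull back to the corresponding characteristic classes.

The two-term complex trivializes

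$$\lambda_E(\xi)=\det R\Gamma(E,f^*\xi)^{-1}.$$

Call this trivialization $t(\xi)$. Up to a constant it is the only homogeneous one, so it is multiplicative in exact sequences up to constants. Moreover $\omega_{\mathcal G_0}=\lambda_E(T_X)$. Under duality for $\mathcal G_0\to X$, its homogeneous generator is the projection onto $\Omega^n_X[n]$. Thus

$$\int_{\mathcal G_0}w(T_X)\,t(T_X)=c\cdot W(X)(\Lambda)\qquad\text{for some }c\ne0.\tag{3.2}$$

**§3.3. Constant maps with one line.** Let $\mathcal G\subset\mathfrak M$ consist of the combs that are constant on $E$ and have a single tail, which is a line. This locus is closed, and we claim it is open.

It suffices to show that the node cannot be smoothed in a family $f_s$ over a disc. Let $y$ be a coordinate on the tail vanishing at the node. In such a family, a flat coordinate on $E$ satisfies $z=u(s)+\epsilon(s)/y$, with $\epsilon(s)\ne0$ for $s\neq0$. Choose a local holomorphic function $g$ on $X$ with $(g\circ f_0)'(0)\ne0$ on the tail. For small $r$ and $s$, the function $g\circ f_s$ is holomorphic on $E$ minus the disc $|y|>r$. Hence

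$$0=-\epsilon(s)^{-1}\oint_{|y|=r}(g\circ f_s)\,dz=\oint_{|y|=r}(g\circ f_s)\,\frac{dy}{y^2}.$$

Letting $s\to0$ gives a contradiction.

So $\mathcal G$ is a proper quasi-smooth derived scheme of virtual dimension $2k$. Translating the node to $p$, we find

$$\mathcal G^{\rm red}=E\times U,\qquad D=E\times D_p,\qquad D_p=U\times_X\mathcal G_0.$$

In particular $D\to\mathcal G$ is a nilpotent thickening.

**§3.4. A relative Picard group.** Let $\Pi$ be the group of isomorphism classes of triples $(\mathcal A,\mathcal B,\iota)$, where $\mathcal A\in\mathrm{Pic}\,\mathcal G$, $\mathcal B\in\mathrm{Pic}\,U$ and $\iota:\mathcal A|_D\cong\mu^*\mathcal B$. Rescaling $\iota$ by a constant does not change the class. The logarithm on the nilpotent ideal of $D$ gives an exact sequence

$$0\to H^1(\mathcal G,\mathcal O(-D))\to\Pi\to\mathrm{Pic}\,U.\tag{3.3}$$

Since $U$ is Fano, $\Pi$ is torsion-free. Put $\Delta=(\mathcal O(D),L^{-1},\mathrm{can})\in\Pi$.

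For a bundle $\xi$ on $X$, let $\lambda(\xi)=\det R\Gamma(C,f^*\xi)^{-1}$. Restricting sections from $C$ to $E$ gives

$$\lambda(\xi)|_D=\lambda_E(\xi)\otimes\mu^*\lambda_U(\xi),$$

where $\lambda_U(\xi)$ is the inverse determinant of the cohomology of $f^*\xi(-\text{node})$ on the line. Trivialize the first factor by $w(\xi)t(\xi)$. This defines a homomorphism

$$\Phi:K_0(X)\to\Pi,\qquad \Phi(\xi)=\big(\lambda(\xi),\,\lambda_U(\xi),\,w(\xi)t(\xi)\big).$$

**Lemma 3.5.** *If $\eta\in K_0(X)$ has $\mathrm{ch}_2(\eta)=0$ in $H^4(X,\mathbb Q)$, then $\Phi(\eta)\in\mathbb Q\Delta$.*

*Proof.* First let $\eta=\rho(\xi)$, where $\xi$ is a bundle of rank $r$ and

$$\rho=\mathrm{Sym}^2-\wedge^2-4\,\mathrm{id}=\psi^2-4.$$

The identity $\mathrm{ch}_2\circ\rho=0$ holds universally. By Riemann–Roch in equivariant Chow groups, $\lambda(\rho)$ is therefore torsion on every quasi-compact open substack of $\mathrm{Bun}_r(E)$.

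Choose a trivialization $s$ of a power $\lambda(\rho)^m$ on the stack of semistable bundles of degree zero. Let $\vartheta$ be the canonical section of the inverse determinant of cohomology on $\mathrm{Pic}^0(E)$. Near the origin, $\vartheta(x)=x\,t$. On $\mathrm{Pic}^0(E)^r$, the rational section $\prod\vartheta(2x_i)/\vartheta(x_i)^4$ of $\lambda(\rho)$ has the same divisor as the elliptic function $\prod\sigma(2x_i)/\sigma(x_i)^4$. Their quotient is a trivialization, and near the origin it equals $w(\rho)t(\rho)$. An invariant power series on $\mathfrak{gl}_r$ is determined by its restriction to diagonal matrices. So, up to a constant,

$$s=\big(w(\rho)t(\rho)\big)^m\quad\text{on }\widehat{\mathfrak{gl}}_r/GL_r.\tag{3.4}$$

Now let $\mathfrak B$ be the stack of rank $r$ bundles on curves of $\mathfrak C$ with at most one node. We require the total degree to be that of $\xi$ on a line, and the degree on $E$ to be zero when there is a node. This stack is smooth, and its nodal locus $\partial\mathfrak B$ is an irreducible divisor with complement in $\mathrm{Bun}_r(E)$. Replacing $m$ by a multiple, we obtain

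$$\lambda(\rho)^m\cong\mathcal O(j\,\partial\mathfrak B)\tag{3.5}$$

for some $j$, on any chosen quasi-compact open substack.

The map $D\to\mathfrak B$ factors through the following quasi-compact stack $\mathfrak D$. A point of $\mathfrak D$ is a point $(u,l)\in E\times U$, a semistable bundle of degree zero on $E$, and an identification of its fibre at $u$ with $\xi_{e(l)}$. It is a locally trivial bundle over $E\times U$, whose fibre is the smooth connected stack of framed semistable bundles.

Every unit on that fibre is constant. Indeed, by Rosenlicht's lemma a unit transforms by a character of $GL_r$ under change of framing. Scalars act trivially, so the character is trivial, and the unit descends to the projective moduli space of semistable bundles.

Restrict (3.5) to $\mathfrak D$ and use $s$ to remove the factor $\lambda_E(\rho)^m$. We get an isomorphism between the pullbacks of $\lambda_U(\eta)^m$ and $L^{-j}$. By the last paragraph it descends to $E\times U$, and then to $U$. Together with (3.4), this says $m\Phi(\eta)=j\Delta$.

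The classes $(\psi^2-4)\xi$ span the kernel of $\mathrm{ch}_2:K_0(X)_{\mathbb Q}\to CH^2(X)_{\mathbb Q}$. Since $CH_0(X)=\mathbb Z$, homological and algebraic equivalence agree in codimension two [BS, Theorem 1]. It remains to show that $\Phi(\xi_\gamma)$ is constant for a family of bundles over a smooth connected projective curve $\Gamma$.

Divide the resulting family of triples by one of its members. As $H^1(U,\mathcal O)=0$, its second entry is pulled back from $\Gamma$, and we can twist it away. What remains is a line bundle on $\mathcal G\times\Gamma$ trivialized along $D\times\Gamma$, that is, a class in $H^1(\mathcal G\times\Gamma,\mathcal O(-D))$. By the Künneth formula, its restriction to $\mathcal G\times\gamma$ does not depend on $\gamma$. ∎

**Proposition 3.6.** *There is an isomorphism $\mathcal O((k-2)D)\cong\omega_{\mathcal G}$ under which $\int_{\mathcal G}\kappa$ is a nonzero constant times $W(X)(\Lambda)$.*

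*Proof.* Adjunction gives $\omega_{\mathcal G}(D)|_D=\omega_D=\mu^*\omega_{U/X}\otimes\omega_{\mathcal G_0}$. Trivializing the last factor by $w(T_X)t(T_X)$ defines an element $\Theta\in\Pi$.

We have $\omega_{\mathcal G}=\lambda(T_X)\otimes\omega_{\mathfrak C}$. The part of $\mathfrak C$ with at most one node consists of an open point and a divisor $\partial\mathfrak C=E\times B\mathrm{Aut}(\mathbb P^1,\infty)$. There $\omega_{\mathfrak C}$ is a power of $\mathcal O(\partial\mathfrak C)$, and the units on $\partial\mathfrak C$ are constant. Hence $\Theta-\Phi(T_X)\in\mathbb Z\Delta$.

By Lemma 3.5, $\Theta\in\mathbb Q\Delta$. Its image in $\mathrm{Pic}\,U$ is $L^{1-k}$, so $\Theta=(k-1)\Delta$. This provides the isomorphism and also describes its restriction to $D$. Up to nonzero constants,

$$\int_{\mathcal G}\kappa=\int_{U\times_X\mathcal G_0}\nu\cdot w(T_X)t(T_X)=\int_{\mathcal G_0}w(T_X)t(T_X),$$

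where the second equality is Lemma 2.4c and base change. Now apply (3.2). ∎

## §4. Combs and Quasimaps

Attaching enough free rational curves makes a map from $E$ unobstructed. Such curves can be chosen only locally, so in this section we organize all the choices into diagrams.

**§4.1. Setting refined: teeth.** Assume from now on that the rational curves of degree $2$ sweep out a proper closed subset $X_2\subset X$.

Choose an étale map $V\to X$ of finite type and a family of free immersions $s_v:\mathbb P^1\to X$, for $v\in V$, such that:

- $s_v(0)$ is the image of $v$;
- all the $s_v$ have the same degree $d>2k$;
- for each $x\in X$, the vectors $s_v'(0)$ with $v$ over $x$ span $T_xX$.

Such a family exists. Finitely many families of very free curves cover $X$ [Ko, IV.3.9]. Precomposing with self-maps of $\mathbb P^1$ makes their degrees equal and large. A general deformation fixing the image of $0$ is then an immersion with general derivative at $0$ [Ko, II.3]. Now take finitely many étale local sections of the evaluation map, which is smooth.

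The curves $s_v$ are called *teeth*. A *lift at $u\in E$* is a point of $V$ over $f(u)$. It specifies a tooth that can be attached at $u$.

**§4.2. Free combs.** A comb is immersed in $X\times E$. If $N$ is its normal bundle, its obstruction space is $H^1(C,N)$. Where this vanishes, $\mathfrak M$ is a smooth algebraic space, whose dimension is the degree plus the number of markings.

Attaching a tail changes $N|_E$ by allowing a simple pole in the tangent direction of the tail [GHS, Lemma 2.6]. If the tail is free, then $N$ is globally generated on it, so sections extend over it and it contributes nothing to $H^1$.

Write $N(-c)=N\otimes\varrho^*\mathcal O_E(-c)$. A comb is *free* if its tails are free and $H^1(N(-c))=0$ for all $c\in E$. Let $\mathfrak T$ be the union of those components of the space of unobstructed combs whose general member is free and has no tails.

**Lemma 4.3.** *(a) Attaching a free immersed tail preserves unobstructedness and freeness.*

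*(b) A free comb lies in $\mathfrak T$. Evaluation at a point of $E$ other than a node is submersive there.*

*(c) A free comb with any one line attached to $E$ lies in $\mathfrak T$.*

*(d) Attaching teeth preserves $\mathfrak T$.*

*Proof.* Part (a) follows from the description of $N$. For (b), $N$ is generated by global sections at every point of $E$. So evaluation is submersive and the nodes can be smoothed.

For (c), the combs in question form a fibre product $U\times_XR$, with $R\to X$ smooth by (b). This is a branch of the derived boundary divisor of $\mathfrak M$, and it is smooth. Hence $\mathfrak M$ is unobstructed along it. Each of its components dominates $U$, so it contains a comb whose line is free. That comb is free by (a), and lies in $\mathfrak T$ by (b).

For (d), the teeth vary in an étale family, so it suffices to apply (a) and (b) to the general member of each component. ∎

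**§4.4. Free quasimaps.** Embed $X$ in a projective space by a multiple of $-K_X$. A *quasimap* on a marked curve $C$ of $\mathfrak C$ is a line bundle with a tuple $\gamma$ of sections satisfying the equations of $X$. The sections may vanish simultaneously at finitely many *base points*, away from nodes and markings. Dividing by the base divisor gives the *residual map*.

Stable quasimaps of a given degree form a proper stack. There is a morphism from stable maps to quasimaps which replaces each maximal unmarked tree by a base point of the same degree [CKM, MOP]. Let $\overline Q$ be the space of unmarked quasimaps. Their domain is always $E$.

Suppose the residual map of $\gamma$ is a comb with free tails, and all base points lie on $E$. Define a coherent sheaf $\mathcal N_\gamma$ on $C$ by gluing two sheaves:

- away from the base points, the normal bundle $N$;
- away from the tails, the pullback by $\gamma$ of the graded module $\bigoplus_{j\ge0}H^0(X,T_X(j))$.

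On the overlap both are $f^*T_X$. The construction works in families and commutes with base change. Call $\gamma$ *free* if $H^1(\mathcal N_\gamma(-c))=0$ for all $c\in E$. A *marked tooth* is a tooth with a marking at $\infty$; it is not contracted in the passage to quasimaps.

**Lemma 4.5.** *(a) Freeness is an open condition. It is preserved by lowering the base divisor and by attaching marked teeth. In particular, the residual map of a free quasimap is a free comb.*

*(b) Any $\gamma\in\overline Q$ becomes free after attaching finitely many suitable marked teeth. Their positions can be taken in any given infinite subset of $E$.*

*Proof.* (a) Openness holds because $H^1$ of a family of curves commutes with base change, and $E$ is proper. If $\gamma'$ is obtained by lowering the base divisor, there is a map $\mathcal N_\gamma\to\mathcal N_{\gamma'}$, since the module above is nonnegatively graded. It is an isomorphism outside finitely many points, hence surjective on $H^1$. The claim about teeth follows from §4.2.

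(b) Fix $c$. After teeth are attached, $H^1(\mathcal N(-c))$ is dual to the space of homomorphisms $\mathcal N_\gamma(-c)\to\omega_E$ that annihilate the direction of every tooth. A nonzero homomorphism is nonzero at almost every point, and the available directions span. One more tooth therefore lowers the dimension of this space, and finitely many make it zero. Conclude by noetherian induction on the closed set of points $c$ where $H^1\neq0$. ∎

**§4.6. The diagrams.** Choose disjoint infinite subsets $\mathbb A',\mathbb A''\subset E\setminus p$. Teeth attached at points of $\mathbb A''$ will be marked, and those at points of $\mathbb A'$ will not.

Let $\mathscr I$ be the set of pairs $\alpha=(I\subset J)$ of finite subsets of $\mathbb A'\cup\mathbb A''$, ordered by

$$(I\subset J)\le(I_1\subset J_1)\iff I\subset I_1\subset J_1\subset J.$$

Think of $I$ as the teeth already attached, and of $J\setminus I$ as teeth held in reserve. Primes denote intersection with $\mathbb A'$ and $\mathbb A''$, so that $\mathscr I=\mathscr I'\times\mathscr I''$ and $\alpha=(\alpha',\alpha'')$. We use five diagrams of spaces.

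- $Q_\alpha$ parametrizes quasimaps with markings indexed by $I''$, together with lifts at $J''\setminus I''$. No tail or marking may lie over $\{p\}\cup(J\setminus I)$, and no base point may lie in $J''\setminus I''$. The quasimap must be free after adding a base point of degree $d$ at each point of $J'\setminus I'$.
- $\mathfrak T_\alpha$ parametrizes combs in $\mathfrak T$ with markings indexed by $I''$, together with lifts at $J\setminus I$. No tail or marking may lie over $J\setminus I$, and the associated quasimap must lie in $Q_\alpha$.
- $\mathfrak P_{\alpha'}$ parametrizes unmarked combs in $\mathfrak T$ with no tail over $J'\setminus I'$, together with lifts at those points.
- $\overline Q_\alpha$ parametrizes points of $\overline Q$ with no base point in $J''$, together with lifts at $J''$. Attaching the teeth at $I''$ must give a point of $Q_\alpha$.
- $\mathcal G_{\alpha'}$ parametrizes points of $\mathcal G$ whose line is not attached in $J'$, together with lifts at $J'$. The constant map with the teeth at $I'$ must be a free comb.

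The last two are étale over $\overline Q$ and $\mathcal G$ respectively.

In the first three diagrams, the transition maps attach the teeth at $I_1\setminus I$ and forget the lifts at $J\setminus J_1$. On quasimaps, attaching an unmarked tooth means adding a base point of degree $d$. In the last two, the transition maps forget lifts, and for $\overline Q_\alpha$ they also add these base points. All of them are well defined by Lemmas 4.3 and 4.5.

Put $\widetilde{\mathfrak P}_\alpha=\mathfrak P_{\alpha'}\times_{\overline Q}\overline Q_\alpha$. Attaching the teeth at $I'$, respectively at $I''$, gives maps of diagrams

$$\mathcal G_{\alpha'}\to\mathfrak P_{\alpha'},\qquad(\widetilde{\mathfrak P}_\alpha\to\overline Q_\alpha)\longrightarrow(\mathfrak T_\alpha\to Q_\alpha).\tag{4.1}$$

**Lemma 4.7.** *For any bounded below complex of étale sheaves,*

$$R\Gamma(\mathcal G,-)\simeq\operatorname*{holim}_{\alpha'}R\Gamma(\mathcal G_{\alpha'},-),\qquad R\Gamma(\overline Q,-)\simeq\operatorname*{holim}_{\alpha''}R\Gamma(\overline Q_{(\alpha',\alpha'')},-).$$

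*Proof.* It suffices to check that over each closed point the fibres of the diagram have contractible homotopy colimit. That colimit is the nerve of the poset of admissible pairs $(I\subset J)$ with lifts at $J$.

Take any finite subposet. By Lemma 4.5b there is a set $K$ with lifts, disjoint from all the sets involved, such that $(K\subset K)$ is admissible. By Lemma 4.5a, every term of

$$(I,J)\ \ge\ (I,J\cup K)\ \le\ (I\cup K,J\cup K)\ \ge\ (K,J\cup K)\ \le\ (K,K)$$

is admissible. This contracts the finite subposet inside the whole poset. ∎

## §5. Vanishing of the Witten Genus

We now remove the pole of $\kappa$ along $D$, extend the resulting class over compactifications, and apply Hodge theory.

**§5.1. The support.** Among stable maps with no marking over $p$, let $S$ be the set of those whose fibre over $p$ either is a line or has degree greater than $2k$. The degree over $p$ is upper semicontinuous. Where it equals $2k$, being a line is an open and closed condition, because $M$ is a connected component. So $S$ is closed.

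Let $\mathfrak Z$ be one of the smooth spaces $\mathfrak T_\alpha$, $\mathfrak P_{\alpha'}$, $\widetilde{\mathfrak P}_\alpha$. Define an open subset $\mathfrak Z^\circ$ by two conditions:

- the comb has at most one line tail;
- if the comb lies in $S$, it is a free comb with a line attached at $p$.

These open subsets are respected by all the maps in §4.6, and $\mathcal G_{\alpha'}$ maps into $\mathfrak P^\circ_{\alpha'}$.

By Lemma 4.3c, the line at $p$ can be replaced by any other line through $f(p)$ without leaving $\mathfrak Z^\circ$. Hence

$$S\cap\mathfrak Z^\circ=D_p=U\times_XR,$$

where $R$ is étale over the space of free combs and smooth over $X$.

**Lemma 5.2.** *(a) If $B\subset R$ is closed of codimension at least $c\ge0$, then $H^i_{U\times_XB}(\mathfrak Z^\circ,\mathcal O)=0$ for $i<2k+c$.*

*(b) The map $R\Gamma_S(\mathfrak Z^\circ,\mathcal O)\to R\Gamma_S(\mathfrak Z^\circ,\mathcal O((k-2)D))$ is a quasi-isomorphism.*

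*Proof.* The normal bundle of $D$ is $\mu^*L^{-1}$, and that of $D_p$ in $D$ is trivial. So the local cohomology of $\mathcal O$ along $D_p$ has an exhaustive filtration with quotients $\mu^*L^{-j}[-2]$, for $j\ge1$. By Lemma 2.4b and flat base change, their direct images on $R$ are

$$R\mathcal Hom(\mathcal F_j|_R,\mathcal O_R)[-2k].$$

Since $R\Gamma_B\mathcal O_R$ lies in degrees $\ge c$, this proves (a).

Likewise, the local cohomology of $\mathcal O((k-2)D)/\mathcal O$ has quotients $\mu^*L^{-j}[-1]$ with $1\le j\le k-2$. Their direct images vanish, which proves (b). ∎

Let $\tau\in H^{2k}_S(\mathfrak Z^\circ,\mathcal O)$ be the unique class that maps to $\kappa$. It is compatible with all our maps.

*Preparation.* For a smooth space $\mathfrak Z$ over $Z$, §A.1 defines $\mathbf R(\mathfrak Z/Z)$ as the cohomology of $\mathcal O$ on a smooth compactification $Y$ of $\mathfrak Z$ relative to $Z$. For our spaces we may assume that $Y$ maps to the coarse space of $\mathfrak M$. Then $S$ makes sense on $Y$, and we write $\mathbf R_S(\mathfrak Z/Z)$ for cohomology with supports in $S$. This is functorial for the maps of §4.6. Indeed, those maps change nothing near $p$, and the fibre over $p$ of a stable limit depends only on the family near $p$.

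**Proposition 5.3.** *The complex $\mathbf R_S(\mathfrak T_\alpha/Q_\alpha)$ has no cohomology in degrees below $2k$. In degree $2k$ it has exactly one class that restricts to $\tau$ on $\mathfrak T_\alpha^\circ$.*

*Proof.* Let $Y$ be a component of a relative compactification, and let $\delta$ be its dimension. Its general member has no tails, so $Y\to Q_\alpha$ is generically finite onto its image. By §5.1, $S$ is a union of fibres of the Stein factorization. We will apply Lemma A.2 to that factorization.

*Step 1: dimensions.* Consider the quasimaps in the image of $S$ that have a base point of degree $d_0\ge2k$ at $p$, and further base points $c_1,\dots,c_r$ of degrees $d_1,\dots,d_r$. All these degrees are even. The residual map is a free comb, so it moves in dimension $\delta-\sum_{i\ge0}d_i$. Allowing the $c_i$ to move, these quasimaps have codimension at least

$$d_0+\sum_{i\ge1}(d_i-1).$$

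Suppose $d_i=2$ for some $i\ge1$. The base point comes from a rational curve of degree $2$, so the residual map sends $c_i$ into $X_2$. By Lemma 4.3b, this raises the bound by one.

Let $S_1\subset S$ be the closed subset where the total degree of the base points exceeds $2k$. The estimate shows that the image of $S$ has codimension at least $2k$, and the image of $S_1$ has codimension at least $2k+2$. Lemma A.2 now gives the first claim, together with an isomorphism

$$H^{2k}_S(Y,\mathcal O)\cong H^{2k}_{S\setminus S_1}(Y\setminus S_1,\mathcal O).\tag{5.1}$$

*Step 2: existence.* Let $\mathfrak T^\flat_\alpha$ be obtained from $\mathfrak T_\alpha$ by forgetting the lifts at $J'\setminus I'$. It is an open subspace of the fibre product of $Q_\alpha$ with the stack of stable maps. Step 1 and Lemma 5.2 apply to it without change, and it suffices to construct the class there.

A point of $S\setminus S_1$ in its compactification maps to a free comb with a line attached at $p$, all other tails being marked. By Lemma 4.3c this comb belongs to $(\mathfrak T_\alpha^\flat)^\circ$. Hence, by separatedness, so does the point itself. Thus $\tau$ is defined along all of $S\setminus S_1$, and it extends by (5.1).

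Now $S\setminus S_1=U\times_XR_0$, where $R_0\subset R$ is the dense open set of combs with no unmarked tails. By Lemma 5.2a with $c=1$, the extension agrees with $\tau$ on the whole of $(\mathfrak T^\flat_\alpha)^\circ$.

*Step 3: uniqueness.* Return to $\mathfrak T_\alpha$. Let $X^\circ\subset X$ be a dense open set over which $V$ is finite. Enlarge $S_1$ to $S_2$ by adding the points of $S\setminus S_1$ where $f(u)\notin X^\circ$ for some $u\in J'\setminus I'$. By Lemma 4.3b, the image of $S_2$ has codimension at least $2k+1$.

The map $\mathfrak T_\alpha\to\mathfrak T^\flat_\alpha$ is finite where all these $f(u)$ lie in $X^\circ$. So Step 2 shows that $S\setminus S_2\subset\mathfrak T^\circ_\alpha$. By Lemma A.2, restriction to $\mathfrak T_\alpha^\circ$ is injective on $H^{2k}_S$. ∎

**Proposition 5.4.** *The image of $\kappa$ in $H^{2k}(\mathcal G,\mathcal O((k-2)D))$ is zero.*

*Proof.* For a diagram of complexes with no cohomology below degree $2k$, we have

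$$H^{2k}\operatorname{holim}=\lim H^{2k}.\tag{5.2}$$

The classes of Proposition 5.3 are compatible, by their uniqueness. They therefore define a class in $H^{2k}\operatorname{holim}_\alpha\mathbf R_S(\mathfrak T_\alpha/Q_\alpha)$. Pull it back along (4.1).

Relative compactifications commute with étale base change. So Lemma 4.7 gives

$$\operatorname*{holim}_\alpha\mathbf R_S(\widetilde{\mathfrak P}_\alpha/\overline Q_\alpha)\simeq\operatorname*{holim}_{\alpha'}\mathbf R_S(\mathfrak P_{\alpha'}/\overline Q).$$

Let $\bar\tau$ be the resulting class on the right.

Restrict $\bar\tau$ to $\operatorname{holim}_{\alpha'}R\Gamma_S(\mathfrak P^\circ_{\alpha'},\mathcal O((k-2)D))$. By Lemmas 4.7 and 5.2 and by (5.2), a class of degree $2k$ there is determined by its restrictions to the spaces $\widetilde{\mathfrak P}^\circ_\alpha$. For $\bar\tau$ these are all $\kappa$. Hence $\bar\tau$ restricts to the image of $\nu$ under the natural map (3.1). Pulling back to $\mathcal G_{\alpha'}$ and using Lemma 4.7 again, we see that $\bar\tau$ maps to the class $\kappa$ on $\mathcal G$.

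Once supports are forgotten, this last map factors through

$$\operatorname*{holim}_{\alpha'}\mathbf R(\mathfrak P_{\alpha'}/\overline Q)\to R\Gamma(\mathcal G,\mathcal O).$$

The components of $\overline Q$ are proper, so the compactifications on the left are proper. Also $\mathcal G^{\rm red}=E\times U$ with $U$ Fano, so it has no holomorphic forms of degree $2k$. By Lemma A.3, the displayed map is zero on $H^{2k}$. ∎

We can now collect the results of §2–§5.

**Theorem 5.5.** *Let $X$ be a spin Fano manifold with $p_1(X)=0$ in $H^4(X,\mathbb Q)$. If $X$ has a system of unobstructed lines, then $W(X)=0$.*

*Proof.* If rational curves of degree $2$ cover $X$, apply Proposition 2.3. Otherwise $k\ge2$ and the assumption of §4.1 holds. Propositions 3.6 and 5.4 then give $W(X)(\Lambda)=0$ for every lattice $\Lambda$. ∎

*Remarks.* (i) The Witten genus is a deformation invariant. It is therefore enough that some Fano deformation of $X$ has a system of unobstructed lines.

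(ii) The proof does not apply to an arbitrary covering family of rational curves. If the family is obstructed, the proofs of Lemmas 2.4 and 4.3c fail. If it has reducible members, $\mathcal G$ has further boundary strata, whose contributions we have not controlled.

## §6. Examples

This section first applies Theorem 5.5 beyond intersections of hypersurfaces, and then constructs projective string manifolds with nonzero Witten genus.

**Corollary 6.1.** *Let $\mathcal E$ be a direct sum of irreducible, globally generated homogeneous vector bundles on a rational homogeneous variety $G/P$. Let $X$ be the zero locus of a section transverse to zero. If $X$ is a Fano string manifold covered by lines of $G/P$, then $W(X)=0$.*

*Proof.* The lines in $G/P$ are free, so their Hilbert scheme is smooth. For each line $\ell$, the restriction $H^0(G/P,\mathcal E)\to H^0(\ell,\mathcal E)$ is surjective. Otherwise, by the Borel fixed point theorem, surjectivity would fail on a Schubert line. But sections of a globally generated line bundle on $G/B$ restrict surjectively to every Schubert variety [BK, §3.1], and this applies to the preimage of that line.

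By Bertini's theorem, a general section of $\mathcal E$ thus induces a transverse section of the bundle $\ell\mapsto H^0(\ell,\mathcal E)$. This means that every line on its zero locus is unobstructed. A free line on $X$ deforms to nearby zero loci, and these are still Fano. Apply Theorem 5.5 to one of them. ∎

**Example 6.2. Linear spaces on two quadrics.** Let $X\subset\mathrm{Gr}(r,4r+4)$ be the variety of $r$-dimensional subspaces that are isotropic for two general quadratic forms. It is the zero locus of a section of $(\mathrm{Sym}^2\mathcal S^*)^{\oplus2}$, where $\mathcal S$ is the tautological bundle. It has dimension $r(2r+3)$, and $-K_X=\mathcal O(2r+2)$.

Put $h=c_1(\mathcal S^*)$ and $a=2\,\mathrm{ch}_2(\mathcal S^*)$. Then

$$p_1(X)=\big((2r+4)a+2h^2\big)-2\big((r+2)a+h^2\big)=0.$$

This identity holds in the torsion-free cohomology of the Grassmannian, so $X$ is string. Every isotropic $r$-space lies in an isotropic $(r+1)$-space, since finding one amounts to solving two quadratic equations in at least $r+4$ variables. So $X$ is covered by lines, and $W(X)=0$ for every $r$.

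**Proposition 6.3.** *The Witten genera of projective string manifolds span the ring of modular forms.*

*Proof.* Write $x_i$ for the standard generators of the cohomology of a product of copies of $\mathbb P^1$. Such a product is stably parallelizable. Hence the stable real tangent bundle of a transverse fibre product over it is the sum of those of the factors.

Start with an Atiyah–Kodaira surface [At]. It has positive signature, is aspherical, and is finite over a product of curves. Its fundamental group is an extension of surface groups, hence good in the sense of Serre [Se, I.2.6]. So it has a finite étale cover $\Sigma_0$ that is spin.

Choose a finite map $\Sigma_0\to\mathbb P^1\times\mathbb P^1$. After composing with a self-map of one factor, we have $\frac12p_1(\Sigma_0)=x_1x_2/b$ for a positive integer $b$. Let $\Sigma$ be the fibre product of $12b$ general translates of $\Sigma_0$. It is smooth by Kleiman's theorem, and it is spin. The equation $\frac12p_1(\Sigma)=12x_1x_2$ holds integrally, since $H^4(\Sigma,\mathbb Z)$ is torsion-free.

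Now let $n=4$ or $6$, and put $h=x_1+\dots+x_n$. Let $B\to(\mathbb P^1)^n$ be the double cover branched along a smooth divisor of class $4h$. Its stable real tangent bundle is $\mathcal O(2h)-\mathcal O(4h)$. So $B$ is spin, and

$$\tfrac12p_1(B)=-6h^2=-12\sum_{i<j}x_ix_j.$$

Take the fibre product of $B$ with one general translate of $\Sigma\times(\mathbb P^1)^{n-2}$ for each pair $i<j$, and let $X$ be a component. Then $X$ is a projective string manifold, finite over $(\mathbb P^1)^n$.

The surfaces do not contribute to the $n$-th power sum of the Chern roots, which is $(2^n-4^n)h^n$. We have $\log(x/\sigma(x))=\sum_{j\ge2}G_{2j}x^{2j}/2j$, where $G_{2j}$ are the Eisenstein series. Therefore

$$W(X)=\frac{2^n-4^n}{n}\Big(\int_Xh^n\Big)\,G_n\ne0.$$

Products of these two manifolds give nonzero multiples of all monomials in $G_4$ and $G_6$. ∎

## Appendix §A. Cohomology of Compactifications

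This appendix records the two general facts used in §5. Both follow from standard theorems.

**§A.1. Definition.** Let $\mathfrak Z\to Z$ be a morphism of algebraic spaces with $\mathfrak Z$ smooth. Consider the smooth spaces $Y$, proper over $Z$, that contain $\mathfrak Z$ as a dense open subspace. By the theorems of Nagata and Hironaka they form a cofiltered system. Put

$$\mathbf R(\mathfrak Z/Z)=\operatorname*{colim}_YR\Gamma(Y,\mathcal O).$$

Smooth spaces have rational singularities, so all the transition maps are quasi-isomorphisms. The same holds with supports. The construction is functorial for commutative squares, by taking closures of graphs and resolving.

**Lemma A.2.** *Let $\phi:Y\to Z$ be proper and birational, with $Y$ smooth and connected. If $B\subset Z$ is closed of codimension at least $c$, then $H^i_{\phi^{-1}B}(Y,\mathcal O)=0$ for $i<c$.*

*Proof.* Let $\delta=\dim Y$. Duality and Grauert–Riemenschneider vanishing give

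$$R\phi_*\mathcal O_Y=R\mathcal Hom(\phi_*\omega_Y,\omega^\bullet_Z)[-\delta].$$

The local cohomology of the dualizing complex $\omega_Z^\bullet$ along $B$ lies in degrees $\ge-\dim B$. The claim follows. ∎

**Lemma A.3.** *Let $Z$ be a quasi-smooth derived scheme with $Z^{\rm red}$ smooth and proper. Let $\{Z_\alpha\}$ be a diagram of étale $Z$-schemes satisfying descent as in Lemma 4.7, and suppose it maps to a diagram $\{\mathfrak Z_\alpha\}$ of smooth spaces. If $H^0(Z^{\rm red},\Omega^j)=0$, then*

$$\operatorname*{holim}_\alpha\mathbf R(\mathfrak Z_\alpha/\mathrm{pt})\to R\Gamma(Z,\mathcal O)$$

*is zero on $H^j$.*

*Proof.* For a smooth space $\mathfrak Z$ with smooth compactification $Y$, put

$$\overline\Omega(\mathfrak Z)=\bigoplus_i\overline{H^0(Y,\Omega^i)}[-i].$$

This does not depend on $Y$, and it is functorial in $\mathfrak Z$. Antiholomorphic forms on $Y$ are closed, so there are natural maps

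$$\overline\Omega(\mathfrak Z)\to R\Gamma(Y,\mathbb C)\to R\Gamma(Y,\mathcal O).$$

Their composite is a quasi-isomorphism, by Hodge theory.

The map $R\Gamma(-,\mathbb C)\to R\Gamma(-,\mathcal O)$ is defined for derived schemes too. It is pullback from the de Rham stack, combined with the comparison theorem, and its source depends only on the reduced scheme. So the map in the lemma factors as

$$\operatorname{holim}\overline\Omega(\mathfrak Z_\alpha)\to\operatorname{holim}\overline\Omega(Z^{\rm red}_\alpha)\to\operatorname{holim}R\Gamma(Z_\alpha,\mathbb C)\to R\Gamma(Z,\mathcal O).$$

On the étale site of $Z^{\rm red}$, each summand of $\overline\Omega$ depends only on function fields and satisfies Galois descent. It is thus the direct image of a sheaf of $\mathbb Q$-vector spaces on the generic points, and has no higher cohomology. By descent, the second term above is $\overline\Omega(Z^{\rm red})$, which vanishes in degree $j$. ∎
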